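\documentclass{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath, amssymb, amsthm, esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Rm}{\textup{Rm}}
\newcommand{\Ric}{\textup{Ric}}
\newcommand{\Vol}{\textup{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The dimension at infinity]{The Dimension at Infinity of Positively Curved K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complete K\"ahler metric on $\C^n$ with positive holomorphic bisectional curvature and volume growth $O(r^{2n-\eps})$ loses at least half of its dimensions at infinity: each of its asymptotic cones has real dimension at most $n$. Every dimension from $1$ to $n$ occurs, and the asymptotic cones need not be metric cones.
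\end{abstract}
\maketitle

\section{Introduction}

Let $(M^{2n},g)$ be a complete noncompact K\"ahler manifold with positive holomorphic bisectional curvature. Yau conjectured that $M$ is biholomorphic to $\C^n$. This was proved for maximal volume growth in \cite{CT,Liu:Yau}, and a proof in general was recently given in \cite{OAI}. It remains to understand the metric, and the first question is what it can look like at infinity. We fix $p\in M$ and write $B_r=B(p,r)$ and $V(r)=\Vol(B_r)$. By the Bishop--Gromov inequality and a theorem of Chen--Zhu \cite{CZ},
\[
c\,r^{n}\leq V(r)\leq C\,r^{2n}\qquad\text{for } r\geq 1 .
\]

K\"ahler-Ricci solitons provide the models at both ends of this range. Cao's expanding solitons \cite{Cao97} have maximal volume growth and are asymptotic to K\"ahler cones. Chodosh--Fong \cite{CF} proved that they are the only K\"ahler expanders of positive bisectional curvature with these asymptotics; see \cite{CD,FLS} for later uniqueness results. A conical structure at infinity is typical of maximal volume growth. In that case every blow-down of $M$ is a metric cone of dimension $2n$ \cite{CC96}, and much is known about its complex geometry \cite{Liu:Yau,Lott}.

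When the volume growth is not maximal, $M$ collapses at infinity, and what is known comes mostly from examples. Cao's steady soliton \cite{Cao96} has $V(r)\sim cr^n$ and blows down to a ray. Other examples are the $U(n)$-invariant metrics of Wu--Zheng \cite{WZ} and the steady solitons of \cite{AC,CCL}. In this paper we study the collapsed case with no symmetry assumption, soliton equation or upper curvature bound.

\begin{definition}\label{def:dim}
An \emph{asymptotic cone} of $(M,g)$ is a pointed Gromov--Hausdorff limit $X$ of $(M,r_i^{-2}g,p)$, where $r_i\to\infty$. By \cite{CC97,CoN} there is an integer $k$ such that the tangent cone of $X$ at almost every point, with respect to a limit measure, is $\R^k$. We call $k$ the \emph{dimension} of $X$.
\end{definition}

Our main result is:

\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $g$ be a complete K\"ahler metric on $\C^n$ whose bisectional curvature is nonnegative everywhere and positive at one point. Suppose that $V(r)=O(r^{2n-\eps})$ for some $\eps>0$, or more generally that
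\begin{equation}\label{eq:hyp}
V(r)=o\big(r^{2n}(\log r)^{-n(n-1)}\big).
\end{equation}
Then every asymptotic cone of $g$ has dimension at most $n$.
\end{theorem}

By \cite{OAI}, this applies to every complete noncompact K\"ahler manifold of positive bisectional curvature which satisfies \eqref{eq:hyp}. Thus an arbitrarily small loss in the exponent of volume growth makes the dimension at infinity drop from $2n$ to at most $n$. We do not know of an earlier bound better than $2n-1$, even for positive sectional curvature. The curvature assumption cannot be relaxed to nonnegativity: the product of $\C$ with the cigar has cubic volume growth and a three-dimensional asymptotic cone. The same is true of the Ricci-flat Taub--NUT metric on $\C^2$.

The dimension is halved for a symplectic reason. Write $\{a,b\}=\langle J\nabla a,\nabla b\rangle$ for the Poisson bracket. We show that at large scales all Lipschitz functions commute in a weak sense, so that the directions which survive in the limit are isotropic.

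\begin{theorem}\label{thm:poisson}
Let $n\geq 2$, and let $g$ be a complete K\"ahler metric on $\C^n$ whose bisectional curvature is nonnegative everywhere and positive at $p$. There is a constant $C$ with the following property. If $r$ is large and $a,b,\chi$ are $1$-Lipschitz functions with $\supp\chi\subset B_r$, then
\begin{equation}\label{eq:poisson}
\frac1r\left|\fint_{B_r}\chi\,\{a,b\}\right|\leq C\left(\frac{V(r)}{r^{2n}}(\log r)^{n(n-1)}\right)^{\frac1{2n^2}} .
\end{equation}
\end{theorem}

This resembles the picture proposed by Kontsevich--Soibelman \cite{KS} for maximal degenerations of Calabi--Yau manifolds, where the collapse is along Lagrangian tori. Here it is forced by the sign of the curvature. Our last result shows that the bound in Theorem \ref{thm:main} is sharp, and that, in contrast with positive sectional curvature, no conical structure need survive.

\begin{theorem}\label{thm:examples}
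Let $n\geq2$ and $n<\kappa<2n$.
\begin{enumerate}
\item For each $k\in\{1,\dots,n\}$ there is a complete K\"ahler metric on $\C^n$ with positive bisectional curvature and $V(r)\asymp r^\kappa$, whose asymptotic cone is unique and has dimension $k$.
\item For $n=2$ there is a complete K\"ahler metric on $\C^2$ with positive bisectional curvature and $V(r)\asymp r^\kappa$, none of whose asymptotic cones is a metric cone or an Alexandrov space.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm:poisson} rests on the following observation. Rescale so that $r=1$. If a curve $\Gamma$ has small area $m$, then the planar isoperimetric inequality shows that $\int_\Gamma\chi\,da\wedge db=O(m^{3/2})$, which is much less than $m$. Since $\{a,b\}\,\omega^n=n\,da\wedge db\wedge\omega^{n-1}$, it suffices to approximate a multiple of $\omega^{n-1}$ by an average of holomorphic curves of small area. We use complete intersections of sections of a line bundle with curvature $N\omega$. Their area is of order $N^{n-1}V(1)$, so the difficulty is to achieve the approximation with $N$ not much larger than $V(1)^{-1/n}$. This is where strict positivity of the curvature enters.

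Several of our tools are borrowed. The combination of $L^2$ estimates and Monge--Amp\`ere masses on these manifolds is inspired by Chen--Zhu \cite{CZ}. The closest earlier result in spirit is Liu's theorem \cite{Liu:vol} that, under positive bisectional curvature, one nonconstant holomorphic function of polynomial growth forces maximal volume growth. We adapt Liu's three circle argument \cite{Liu:3c} and Wu's proof of the strict plurisubharmonicity of Busemann functions \cite{Wu}. Approximation by Bergman kernels through the Ohsawa--Takegoshi theorem is due to Demailly \cite{Dem92}, and we use random sections as in Shiffman--Zelditch \cite{SZ}.

The paper is organized as follows. Section \ref{sec:prelim} contains background material. In Section \ref{sec:bergman} we prove an effective lower bound for Bergman kernels. In Section \ref{sec:curves} we show that such a bound controls Poisson brackets. Theorems \ref{thm:main} and \ref{thm:poisson} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:examples} in Section \ref{sec:examples}. We close with some open questions in Section \ref{sec:further}.

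\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:proof}, $(M,g)$ is a complete K\"ahler manifold of complex dimension $n\geq2$ with nonnegative bisectional curvature. We assume that $M$ is Stein and that the K\"ahler form has a global potential, $\omega=dd^c\varphi$, where $dd^c=\sqrt{-1}\partial\bar\partial$. These are the only properties of $\C^n$ that we use. We normalize $\varphi(p)=0$ and write $d_p=d(p,\cdot)$. In this section constants depend only on $n$.

\subsection{Plurisubharmonic functions}
The bisectional curvature of unit vectors $e,e'$ is
\[
K_\C(e,e')=\Rm(e,e',e',e)+\Rm(Je,e',e',Je).
\]
A function $u$ is \emph{$\omega$-psh} if $u+\varphi$ is plurisubharmonic, and we then write $\omega_u=\omega+dd^cu$. For smooth $u$ this means that
\begin{equation}\label{eq:psh}
D^2u(e,e)+D^2u(Je,Je)\geq-2\qquad\text{for all unit vectors } e .
\end{equation}
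An upper semicontinuous $u\not\equiv-\infty$ is $\omega$-psh exactly when \eqref{eq:psh} holds, at the point of contact, for each smooth function touching $u$ from above. By the complex Hessian comparison theorem \cite{LW,CN}, the function $-d_p^2/2$ is $\omega$-psh, and $D^2d_p(J\nabla d_p,J\nabla d_p)\leq1/d_p$ in the barrier sense.

Since $\Ric\geq0$, we have volume comparison and the Poincar\'e inequality. We also have the mean value and weak Harnack inequalities (see \cite{LS,SC}):
\begin{align}
F\geq0,\ \ \Delta F\geq-2n\rho^{-2}F\quad&\Longrightarrow\quad F(x)\leq C\fint_{B(x,\rho)}F,\label{eq:mv}\\
h\leq0,\ \ \Delta h\geq-2n\rho^{-2}\ \text{ on }B_{2\rho}\quad&\Longrightarrow\quad\fint_{B_\rho}|h|\leq C(1+|h(p)|).\label{eq:wh}
\end{align}

\subsection{Cutoff functions}
Although we have no upper curvature bound, there are cutoff functions with bounded complex Hessian.

\begin{lemma}\label{lem:cutoff}
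There are a number $\Lambda=\Lambda(n)>2$ and a smooth function $\varrho$ such that $\varrho\leq0$ on $B_1$, $\varrho\geq1$ outside $B_{\Lambda-1}$, and $|d\varrho|+|dd^c\varrho|\leq C$ on $B_\Lambda$.
\end{lemma}
\begin{proof}
Let $P(x,t)$ be the heat kernel based at $p$, and put $\varrho=-\log(V(1)P(\cdot,1))-C_0$. For suitable $C_0$ and $\Lambda$, the first two properties follow from the two-sided Gaussian bounds of Li--Yau \cite{LY}. These bounds and the spectral theorem give $|\partial_tP|\leq C/V(1)\leq CP$ on $B_\Lambda\times\{1\}$. The Li--Yau gradient estimate then bounds $|d\varrho|$, and hence $|\Delta\varrho|$, on $B_\Lambda$. Finally, the matrix Harnack inequality of Cao--Ni \cite{CN}, valid on any complete K\"ahler manifold with $K_\C\geq0$, says that $dd^c\varrho\leq C\omega$. Together with the bound on the trace, this bounds $|dd^c\varrho|$.
\end{proof}

We set $U=\{\varrho<\frac12\}$, so that $\overline{B}_1\subset U\Subset B_\Lambda$. The next lemma is a Chern--Levine--Nirenberg inequality whose constant is unaffected by collapsing.

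\begin{lemma}\label{lem:cln}
Let $v$ and $h$ be $\omega$-psh on $B_\Lambda$, with $v$ smooth, $|v|\leq2$ and $h\leq0$. Then
\[
\int_U(1-h)\,\omega_v^n\leq C\int_{B_\Lambda}(1-h)\,\omega^n .
\]
\end{lemma}
\begin{proof}
Let $\theta$ be a cutoff function of $\varrho$. Completing the square in the first order terms gives
\[
dd^c(\theta^2e^v)\geq e^v\big(\theta^2dd^cv-4\,d\theta\wedge d^c\theta+dd^c\theta^2\big)\geq e^{-2}\theta^2\omega_v-C\omega .
\]
For $T=\omega_v^j\wedge\omega^{n-1-j}$ we have
\[
\int(1-h)\,dd^c(\theta^2e^v)\wedge T=-\int\theta^2e^v\,dd^ch\wedge T\leq C\int_{\supp\theta}\omega\wedge T .
\]
Thus $\int\theta^2(1-h)\,\omega_v\wedge T\leq C\int_{\supp\theta}(1-h)\,\omega\wedge T$. We apply this $n$ times, with nested cutoffs between $U$ and $\{\varrho<1\}$.
\end{proof}

\subsection{Bergman kernels}
For $N>0$, let $\cH_N$ be the Hilbert space of holomorphic functions with $\int_M|f|^2e^{-N\varphi}<\infty$. For an orthonormal basis $\{s_j\}$, put
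\[
\cB_N=\sum_j|s_j|^2e^{-N\varphi}=\sup_{\|f\|\leq1}|f|^2e^{-N\varphi}.
\]
Applying \eqref{eq:mv} to $|f|^2e^{-N\varphi}$ gives
\begin{equation}\label{eq:upper}
\cB_N(x)\leq C/\Vol\big(B(x,N^{-1/2})\big).
\end{equation}
We use three standard results. We state them for functions rather than $n$-forms, which is permitted because $\Ric\geq0$.

\begin{enumerate}
\item[(A)] (Peak sections, \cite{Tian}, \cite[Chapter 6]{MM}.) For each $x$ we have $\liminf_{N\to\infty}N^{-n}\cB_N(x)\geq c>0$.

\item[(B)] (H\"ormander's estimate, \cite{Dem82}.) Let $\Psi$ be plurisubharmonic on $M$. Let $\alpha$ be a smooth, compactly supported, $\bar\partial$-closed $(0,1)$-form, with $dd^c\Psi\geq\omega$ near $\supp\alpha$. Then $\alpha=\bar\partial e$ for some $e$ with $\int|e|^2e^{-\Psi}\leq C\int|\alpha|^2e^{-\Psi}$.

\item[(C)] (Ohsawa--Takegoshi--Manivel, \cite{OT,Dem00}.) Let $M'\subset M$ be a Stein open set and let $\mu>0$. Let $s:M'\to\C^n$ be holomorphic and transverse to $0$, with $|s|^2e^{-\mu\varphi}\leq e^{-2}$, and suppose that $s(x)=0$. If $N\geq(n+1)\mu$, there is a holomorphic function $f$ on $M'$ with $\int_{M'}|f|^2e^{-N\varphi}\leq1$ and
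\[
|f|^2e^{-N\varphi}\geq c\,|ds_1\wedge\dots\wedge ds_n|^2e^{-n\mu\varphi}\qquad\text{at }x .
\]
\end{enumerate}
Statement (C) is the extension theorem for the discrete set $s^{-1}(0)$, applied to data which vanish except at $x$. Here $s$ is regarded as a section of the trivial bundle with metric $e^{-\mu\varphi}$.

\section{An Effective Bound for the Bergman Kernel}\label{sec:bergman}

In this section we assume in addition that $K_\C>0$ at $p$. Constants may depend on $(M,g,\varphi,p)$, but not on the radius $r$, which we take to be large. We set
\begin{equation}\label{eq:nuL}
\nu=V(r)^{1/n},\qquad L=\frac{r^2\log r}{\nu}.
\end{equation}
Since $M$ has infinite volume and $V(r)\leq Cr^{2n}$, we have $\nu\to\infty$, $\nu\leq Cr^2$ and $L\geq c\log r$. We fix a holomorphic coordinate ball $\{|z|<1\}\subset B_1$ centered at $p$.

We first convert the volume of $B_r$ into a pole at $p$.

\begin{lemma}\label{lem:pole}
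There is an $\omega$-psh function $u\leq0$ on $M$ whose Lelong number at $p$ is at least $c\nu$, and which satisfies $\sup_{\overline B_1}u\geq-Cr^2\log r$.
\end{lemma}
\begin{proof}
Fix $r$. By (A) and Fatou's lemma, $\int_{B_r}\cB_N\geq c_0N^nV(r)$ for large $N$, with $c_0=c_0(n)>0$. Let $\cH_N'\subset\cH_N$ consist of the functions vanishing to order at least $m=\lfloor(c_0/2)^{1/n}N\nu\rfloor$ at $p$, and let $\cB_N'\leq\cB_N$ be its Bergman function. The integral of $\cB_N-\cB_N'$ over $M$ is the codimension of $\cH_N'$, which is at most $m^n$. Hence $\fint_{B_r}\cB_N'\geq c_0N^n/2$. So for large $N$ there is a unit vector $f_N\in\cH_N'$ such that the $\omega$-psh function
\[
u_N=N^{-1}\log|f_N|^2-\varphi
\]
is nonnegative somewhere in $B_r$. By \eqref{eq:upper}, $u_N\leq o(1)$ locally uniformly. A subsequence therefore converges in $L^1_{\mathrm{loc}}$ to an $\omega$-psh function $u\leq0$. By Hartogs' lemma, $u(x_0)=0$ for some $x_0\in\overline B_r$. By upper semicontinuity of Lelong numbers, the Lelong number of $u$ at $p$ is at least $c\nu$.

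For the last assertion we may assume that $d_p(x_0)>1$. Let
\[
\beta(t)=9r^2\log\frac t{2r}+4r^2-t^2 .
\]
On $[1,2r]$ we have $\beta'>0$ and $\beta''+\beta'/t=-4$. By Hessian comparison, $\beta(d_p)$ has upper barriers which violate \eqref{eq:psh} in the radial direction. Hence $u-\beta(d_p)$ has no local maximum in $\{1<d_p<2r\}$. This function is nonpositive where $d_p=2r$, and it is positive at $x_0$ because $\beta(r)<0$. So it is positive at a point with $d_p=1$, and at that point $u>\beta(1)\geq-9r^2\log2r$.
\end{proof}

The form $\omega_u$ is large near $p$, but possibly in only one direction. Positive curvature allows us to spread this positivity to all directions.

\begin{lemma}\label{lem:strict}
There are $\delta>0$, independent of $r$, and a $\nu$-Lipschitz $\omega$-psh function $\tilde u\leq0$ on $M$ such that
\[
\omega_{\tilde u}\geq c\nu\,\omega\ \text{ on }B_\delta,\qquad\tilde u(p)\geq-Cr^2\log r .
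\]
\end{lemma}
\begin{proof}
Let $u$ be as in Lemma \ref{lem:pole}, put $u_1=\sup_{\overline B_1}u$, and define
\[
\tilde u(x)=\max_{y\in M}\big(u(y)-\nu\,d(x,y)\big).
\]
This function is nonpositive and $\nu$-Lipschitz. It is at least $u_1-2\nu$ on $B_1$, which gives the bound for $\tilde u(p)$. The bound on the Lelong number gives $u\leq u_1+C+c\nu\log|z|$ on the coordinate ball. We may thus fix $\delta$, with $B_{2\delta}$ inside this ball, such that $u\leq u_1-3\nu$ and $K_\C\geq c$ on $B_{2\delta}$. If $x\in B_\delta$, every maximizing point $y$ then lies outside $B_{2\delta}$.

Let a smooth function $\psi$ touch $\tilde u$ from above at some $x\in M$, and let $y$ be a maximizing point. If $y=x$, then $\psi$ touches $u$ from above and satisfies \eqref{eq:psh}. Otherwise let $\gamma$ be a minimizing unit speed geodesic from $x$ to $y$, and let $e$ be a parallel unit field along it. Choose holomorphic discs $x(\zeta)$ and $y(\zeta)$ through $x$ and $y$ whose first derivatives at $\zeta=0$ are $e$ and $Je$. Join them by a smooth two-parameter variation of $\gamma$ with variation fields $e$ and $Je$, and let $\ell(\zeta)$ denote its length. Holomorphic discs are harmonic maps, so the boundary terms cancel when we add the two second variation formulas:
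\[
\Delta_\zeta\ell(0)=-\int_\gamma K_\C(e,\gamma').
\]
The function $\psi(x(\zeta))+\nu\ell(\zeta)$ touches $u(y(\zeta))$ from above at $0$, so its Laplacian there is at least $-2$. That is,
\[
D^2\psi(e,e)+D^2\psi(Je,Je)\geq-2+\nu\int_\gamma K_\C(e,\gamma').
\]
The integral is always nonnegative, and it is at least $c\delta$ if $x\in B_\delta$. This proves the lemma.
\end{proof}

\begin{proposition}\label{prop:bergman}
There is a smooth function $F\geq0$ on $M$ such that
\[
dd^c\log F\geq-\frac C\nu\,\omega,\qquad F(p)\geq e^{-CL},\qquad\cB_N\geq F\ \text{ for all }N\geq\frac C\nu .
\]
\end{proposition}
\begin{proof}
Fix a cutoff function $\vartheta$ supported in $B_\delta$ and equal to $1$ near $p$. Put $\lambda=C_0/\nu$ and
\[
\Psi=\lambda\big((\varphi+\tilde u)+(\varphi-d_p^2/2)\big),\qquad\Psi'=\Psi+(n+1)\vartheta\log|z|^2\leq\Psi .
\]
By Lemma \ref{lem:strict}, we can fix $C_0$ independently of $r$ so that $\Psi'$ is plurisubharmonic on $M$ and $dd^c\Psi'\geq\omega$ on $B_\delta$. The same lemma gives $\Psi\geq-CL$ on $B_\delta$. Write $z_0=1$, and use (B) with the weight $\Psi'$ to solve $\bar\partial e_j=\bar\partial(\vartheta z_j)$ for $0\leq j\leq n$. The pole of $\Psi'$ forces $e_j$ to vanish to second order at $p$. Hence $f_j=\vartheta z_j-e_j$ is holomorphic and has the same $1$-jet as $z_j$ at $p$. Put $\mu=2\lambda$. Since $\tilde u\leq0$,
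\[
\int_M|f_j|^2e^{-\mu\varphi}e^{\lambda d_p^2/2}\leq e^{CL}.
\]
We apply \eqref{eq:mv} on unit balls, which have volume at least $c(1+d_p)^{-2n}$, and find that
\[
|f_j|^2e^{-\mu\varphi}\leq e^{CL}(1+d_p)^{2n}e^{-\lambda(d_p-1)_+^2/2}\leq C\lambda^{-n}e^{CL}\leq e^{C'L}.
\]
After multiplying all $f_j$ by a constant of the form $e^{-CL}$, we thus have $\sum_j|f_j|^2e^{-\mu\varphi}\leq e^{-2}$ on $M$. Consider the Wronskian
\[
W=\sum_{j=0}^n(-1)^jf_j\,df_0\wedge\dots\wedge\widehat{df_j}\wedge\dots\wedge df_n ,
\]
and let $F=c\,|W|^2e^{-(n+1)\mu\varphi}$, with $c$ as in (C). Then $F(p)\geq e^{-CL}$. Since $\Ric\geq0$, we also have $dd^c\log F\geq-(n+1)\mu\,\omega$.

Now let $x$ be a point of the Stein manifold $M'=\{W\neq0\}$. A unitary change of $(f_0,\dots,f_n)$ does not affect $|W|$, so we may assume that $s=(f_1,\dots,f_n)$ vanishes at $x$. At every zero of $s$ we have $W=f_0\,df_1\wedge\dots\wedge df_n$. Thus $s$ is transverse to $0$ on $M'$. For $N\geq(n+1)\mu$, (C) provides a function $f$ on $M'$ of norm at most one with $|f|^2e^{-N\varphi}\geq F$ at $x$. Being square integrable, $f$ extends holomorphically across $\{W=0\}$. Hence $\cB_N(x)\geq F(x)$.
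\end{proof}

\section{Holomorphic Curves of Small Area}\label{sec:curves}

In this section we work at unit scale, write $V=V(1)$, and use constants depending only on $n$. Strict positivity of the curvature is not needed.

\begin{proposition}\label{prop:curves}
Let $N\geq1$ and $\eps>0$. Let $s_1,\dots,s_D$ be holomorphic functions and put
\[
w=\frac1N\log\sum_{j=1}^D|s_j|^2-\varphi .
\]
Suppose that there is an $\omega$-psh function $h\leq0$ on $B_\Lambda$, with $\int_{B_\Lambda}|h|\leq V$, such that
\[
\eps h\leq\max(w,-2)\leq0\qquad\text{on }B_\Lambda .
\]
Then, for all $1$-Lipschitz functions $a,b,\chi$ with $\supp\chi\subset B_1$,
\[
\left|\fint_{B_1}\chi\,\{a,b\}\right|\leq C\eps^{1/2}+C(N^{n-1}V)^{1/2}.
\]
\end{proposition}

\begin{proof}
Since $|\chi|\leq2$, we may assume that $\eps\leq1$. By approximation we may assume that $a,b,\chi$ are smooth. Put $\beta=da\wedge db$. We must estimate $\int\chi\,\beta\wedge\omega^{n-1}$.

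Let $\gamma$ be a smooth convex function with $\gamma(t)=t$ for $t\geq-1$ and $\gamma(t)=-2$ for $t\leq-3$. Then $v=\gamma(w)$ is smooth and $\omega$-psh, and $\max(\eps h,-2)\leq v\leq0$ on $B_\Lambda$. Define a K\"ahler form on $B_\Lambda$ by
\begin{equation}\label{eq:Omega}
\Omega=2\omega+dd^ce^v\geq\omega+e^{-2}(\omega_v+dv\wedge d^cv).
\end{equation}
Lemma \ref{lem:cln}, applied to $e^v/2$ and $h$, gives
\begin{equation}\label{eq:masses}
\int_U\Omega^n\leq CV,\qquad\int_U|v|\,\Omega^n\leq\eps\int_U|h|\,\Omega^n\leq C\eps V .
\end{equation}

\smallskip
\emph{Step 1: replacing $\omega$ by $\omega_v$.} Let $S=\sum_{j=0}^{n-2}\omega_v^j\wedge\omega^{n-2-j}$, so that $\omega_v^{n-1}-\omega^{n-1}=dd^cv\wedge S$. Let $\theta$ be a cutoff function of $\varrho$, supported in $U$ and equal to $1$ on $B_1$. Since $dv\wedge d^cv=\frac12dd^cv^2+|v|\,dd^cv$, we obtain from \eqref{eq:masses} that
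\[
\int\theta\,dv\wedge d^cv\wedge\omega\wedge S=\int\Big(\frac{v^2}2\,dd^c\theta+\theta|v|\,dd^cv\Big)\wedge\omega\wedge S\leq C\eps V .
\]
The form $S$ is strongly positive. That is, at each point, wedging with $S$ is a positive combination of evaluations on complex $2$-planes. On such a plane $\Pi$, the form $d\chi\wedge\beta\wedge d^cv$ has norm at most $C\big|dv|_\Pi\big|$. By Stokes' theorem and the Cauchy--Schwarz inequality,
\[
\left|\int\chi\,\beta\wedge dd^cv\wedge S\right|\leq C\Big(\int_{B_1}\omega^2\wedge S\Big)^{\frac12}\Big(\int_{B_1}dv\wedge d^cv\wedge\omega\wedge S\Big)^{\frac12}\leq C\eps^{1/2}V .
\]
Next let $\phi=\chi\,\eta(v)$, where $\eta$ is a cutoff function which equals $1$ on $[-\frac14,0]$ and vanishes on $(-\infty,-\frac12]$. Then $|\chi-\phi|\leq C|v|$, and \eqref{eq:masses} gives
\begin{equation}\label{eq:step1}
\left|\int\chi\,\beta\wedge\omega^{n-1}-\int\phi\,\beta\wedge\omega_v^{n-1}\right|\leq C\eps^{1/2}V .
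\end{equation}
By \eqref{eq:Omega} we have $|d\phi|_\Omega\leq C$. Moreover $\phi$ has compact support in $G=U\cap\{v>-1\}$. On $G$ we have $v=w$, and the $s_j$ have no common zero.

\smallskip
\emph{Step 2: random curves.} Let $\sigma_1,\dots,\sigma_{n-1}$ be linear combinations of $s_1,\dots,s_D$ whose coefficients are independent standard complex Gaussians. Put $Z_0=G$ and $Z_j=Z_{j-1}\cap\{\sigma_j=0\}$. By Sard's theorem these intersections are almost surely transverse. Let $\xi_j=\log(|\sigma_j|^2/\sum_i|s_i|^2)$. The Poincar\'e--Lelong formula on $Z_{j-1}$ reads
\begin{equation}\label{eq:PL}
2\pi[Z_j]=(N\omega_v+dd^c\xi_j)\wedge[Z_{j-1}].
\end{equation}
The function $\xi_j$ is independent of $Z_{j-1}$. The law of $\xi_j(x)$ is that of $\log|\zeta|^2$ for a standard complex Gaussian $\zeta$, for every $x\in G$. In particular $\E\xi_j$ is constant, and so
\begin{equation}\label{eq:crofton}
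\E[Z_{n-1}]=(N\omega_v/2\pi)^{n-1}\qquad\text{on }G .
\end{equation}

We also need a second moment bound. Choose cutoff functions $\theta_0,\dots,\theta_{n-1}$ with compact support in $G$, each the product of a function of $\varrho$ and a function of $v$, so that $\theta_{j-1}=1$ on $\supp\theta_j$ and $\theta_{n-1}=1$ on $\supp\phi$. By Lemma \ref{lem:cutoff} and \eqref{eq:Omega}, we can arrange that $-C\Omega\leq dd^c\theta_j\leq C\Omega$. Let $m_j=\int_{Z_j}\theta_j\,\Omega^{n-j}$. Testing \eqref{eq:PL} against $\theta_j\Omega^{n-j}$ gives
\[
m_j\leq C\int_{Z_{j-1}}(N+|\xi_j|)\,\theta_{j-1}\,\Omega^{n-j+1}.
\]
Conditioning on $Z_{j-1}$ and using Minkowski's inequality, we get $\E m_j^2\leq CN^2\,\E m_{j-1}^2$. Since $m_0\leq CV$, the random variable $m=m_{n-1}$ satisfies
\begin{equation}\label{eq:moment}
\E m^2\leq C(N^{n-1}V)^2 .
\end{equation}

\smallskip
\emph{Step 3: the isoperimetric inequality.} We give the curve $\Gamma=Z_{n-1}$ the metric induced by $\Omega$. Since $\Omega\geq\omega$, the functions $a$ and $b$ are $1$-Lipschitz on $\Gamma$. For a regular value $t\neq0$ of $\phi|_\Gamma$, let $\Gamma_t$ be $\Gamma\cap\{\phi\geq t\}$ if $t>0$, and $\Gamma\cap\{\phi\leq t\}$ if $t<0$. This is a compact surface of area at most $m$. Let $\ell(t)$ be the length of its boundary.

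On a closed loop of length $l$ we have $|\oint a\,db|\leq l^2$, because we may subtract a constant from $a$. Stokes' theorem therefore gives
\[
\Big|\int_{\Gamma_t}\beta\Big|\leq\min\big(\ell(t)^2,m\big)\leq m^{1/2}\ell(t).
\]
Integrating in $t$ and using the coarea formula, we find that
\[
\Big|\int_\Gamma\phi\,\beta\Big|\leq m^{1/2}\int_\Gamma|d\phi|\leq Cm^{3/2}.
\]
Now take expectations. By \eqref{eq:crofton} and \eqref{eq:moment},
\[
\Big|\int\phi\,\beta\wedge\omega_v^{n-1}\Big|\leq CN^{1-n}(N^{n-1}V)^{3/2}=C(N^{n-1}V)^{1/2}\,V .
\]
Together with \eqref{eq:step1}, this proves the proposition.
\end{proof}

\section{Proof of the Main Result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Let $\nu$ and $L$ be as in \eqref{eq:nuL}, and define $A>0$ by
\[
A^{-n}=L^{n-1}\frac{V(r)}{r^{2n}}=\frac{(\log r)^n}{L}=\left(\frac{V(r)}{r^{2n}}(\log r)^{n(n-1)}\right)^{1/n}.
\]
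The right hand side of \eqref{eq:poisson} is $CA^{-1/2}$ and the left hand side is at most $2$, so we may assume that $A\geq1$. Note also that $A\leq L$.

Put $N=AL/r^2=A\nu^{-1}\log r$. For large $r$, Proposition \ref{prop:bergman} gives $\cB_N\geq F$. On the other hand, \eqref{eq:upper} and volume comparison give
\[
\cB_N\leq C(AL)^n/V(r)\leq e^{C_1L}\qquad\text{on }B_{2\Lambda r}.
\]
Thus $h_0=L^{-1}\log(F/2)-C_1$ is nonpositive on $B_{2\Lambda r}$. By Proposition \ref{prop:bergman}, $h_0(p)\geq-C$ and
\[
dd^ch_0\geq-\frac C{\nu L}\,\omega=-\frac C{r^2\log r}\,\omega\geq-r^{-2}\omega .
\]
So \eqref{eq:wh} gives $\int_{B_{\Lambda r}}|h_0|\leq C_2V(r)$ for some constant $C_2\geq1$.

The set $K=\overline B_{\Lambda r}\cap\{h_0\geq-2A\}$ is compact, and $\cB_N>0$ on it. Hence finitely many elements $s_1,\dots,s_D$ of an orthonormal basis of $\cH_N$ satisfy $\sum_{j\leq D}|s_j|^2e^{-N\varphi}\geq\cB_N/2$ on $K$. Let
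\[
w=\frac1{AL}\log\Big(e^{-C_1L}\sum_{j\leq D}|s_j|^2\Big)-\frac\varphi{r^2}.
\]
Then $w\leq0$ on $B_{\Lambda r}$ and $w\geq h_0/A$ on $K$. It follows that $h_0/A\leq\max(w,-2)\leq0$ on $B_{\Lambda r}$.

We now apply Proposition \ref{prop:curves} to the metric $r^{-2}g$ and the functions $a/r$, $b/r$, $\chi/r$. We take $h=h_0/C_2$ and $\eps=C_2/A$, with $AL$ in place of $N$. This bounds the left hand side of \eqref{eq:poisson} by
\[
CA^{-1/2}+C\Big((AL)^{n-1}\frac{V(r)}{r^{2n}}\Big)^{1/2}=2CA^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Neither \eqref{eq:hyp} nor the asymptotic cones depend on the base point, so we may assume that $K_\C>0$ at $p$. Let $X$ be the limit of $(M,g_i,p)$, where $g_i=r_i^{-2}g$, and suppose that $\R^k$ is a tangent cone at $x\in X$. Choose points $x_i$ converging to $x$. In what follows, balls, gradients and brackets refer to $g_i$.

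Fix a small $\eps>0$. By Cheeger--Colding \cite{CC96}, there is $\rho>0$ such that for all large $i$ there are harmonic functions $b^1,\dots,b^k$ on $B(x_i,4\rho)$ with $|\nabla b^j|\leq C(n)$ and
\begin{equation}\label{eq:split}
\fint_{B(x_i,4\rho)}\big|\langle\nabla b^j,\nabla b^l\rangle-\delta_{jl}\big|+\rho\,|D^2b^j|\leq\eps .
\end{equation}
Since $J$ is parallel, $|\nabla\{b^j,b^l\}|\leq C(n)(|D^2b^j|+|D^2b^l|)$. By the Poincar\'e inequality there are constants $q_{jl}$, depending on $i$, such that
\[
\fint_{B(x_i,\rho)}\big|\{b^j,b^l\}-q_{jl}\big|\leq C(n)\eps .
\]

Extend each $b^j$ from $B(x_i,\rho)$ to a $C(n)$-Lipschitz function on $M$, and let $\chi=(\rho-d(x_i,\cdot))_+$. The closures of the balls $B(x_i,\rho)$ lie in a ball about $p$ of fixed radius $R$, and they occupy a definite fraction of its volume. We apply Theorem \ref{thm:poisson} with $r=Rr_i$. By \eqref{eq:hyp},
\[
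\fint_{B(x_i,\rho)}\chi\,\{b^j,b^l\}\to0\qquad\text{as }i\to\infty .
\]
As $0\leq\chi\leq\rho$ and $\fint_{B(x_i,\rho)}\chi\geq c(n)\rho$, this shows that $|q_{jl}|\leq C(n)\eps$ for large $i$.

Combining this with \eqref{eq:split}, we find a point at which the Gram matrix of the $2k$ vectors
\[
\nabla b^1,\dots,\nabla b^k,\ J\nabla b^1,\dots,J\nabla b^k
\]
is within $C(n)\eps$ of the identity. For small $\eps$ these vectors are linearly independent. Hence $2k\leq2n$.
\end{proof}

\section{Examples}\label{sec:examples}

Our examples are toric, and we use the standard description of such metrics in action-angle coordinates \cite{Gui,Abr}. Call a smooth function $m$ on $[0,\infty)$ \emph{admissible} if $m(0)=0$, $m'(0)=1$ and $m'\geq1$. It determines a smooth increasing concave function $H$ by the conditions $H'/H=1/m$, $H(0)=0$ and $H'(0)=2$. Given admissible functions $m_0,\dots,m_n$, define on the orthant $\{x_1,\dots,x_n>0\}$
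\[
G=\sum_{j=0}^n\frac{dx_j^2}{H_j(x_j)},\qquad x_0=1+x_1+\dots+x_n,
\]
and let $g=G_{ij}\,dx_idx_j+G^{ij}\,d\theta_id\theta_j$, with sums over $1\leq i,j\leq n$.

We have $G=D^2u$, where $u$ is superlinear and $u-\frac12\sum_{i\geq1}x_i\log x_i$ is smooth up to the boundary. So $g$ extends to a smooth K\"ahler metric on $\C^n$, with coordinates $z_i=\exp(\partial_iu+\sqrt{-1}\theta_i)$. The functions $\rho_j=\int_0^{x_j}H_j^{-1/2}$ embed the orbit space isometrically as a hypersurface in $\R^{n+1}$. Since $\rho_0$ is proper and $1$-Lipschitz, $g$ is complete. Since $H_j(x)\leq2x$, the torus orbits have diameter $O(\sqrt{x_0})$.

\begin{lemma}\label{lem:curv}
Represent $(1,0)$-vectors by $\xi,\eta\in\C^n$, using the coordinates $x_i$. Put $\xi_0=\sum_{i\geq1}\xi_i$ and $\alpha_j=\xi_j/\sqrt{m_j}$, and define $\beta_j$ from $\eta$ in the same way. Let $Q(\alpha,\beta)=\sum_{i\geq1}\alpha_i\bar\beta_i-\alpha_0\bar\beta_0$. Up to a positive constant, the curvature tensor evaluated on $(\xi,\bar\xi,\eta,\bar\eta)$ is
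\begin{equation}\label{eq:curv}
\sum_{j=0}^n\frac{m_j'-1}{H_j}\,|\alpha_j\beta_j|^2+\frac{Q(\alpha,\alpha)Q(\beta,\beta)+|Q(\alpha,\beta)|^2}{H_0+\dots+H_n},
\end{equation}
where $m_j$, $m_j'$ and $H_j$ are evaluated at $x_j$. In particular, $K_\C>0$ wherever $m_1+\dots+m_n<m_0$.
\end{lemma}
\begin{proof}
Under the Legendre transform, the usual formula for the curvature of a K\"ahler potential becomes
\[
u_{\xi\bar\xi\eta\bar\eta}-G^{ij}\big(u_{\xi\bar\xi i}\,u_{\eta\bar\eta j}+u_{\xi\bar\eta i}\,u_{\bar\xi\eta j}\big),
\]
where subscripts denote derivatives. The first term equals $\sum_j(m_j'+1)|\alpha_j\beta_j|^2/H_j$. The covector $u_{\xi\bar\eta\,\cdot}$ is $-\sum_jH_j^{-1}\alpha_j\bar\beta_j\,dx_j$. The squared $G$-norm of a covector $\sum_{j=0}^np_j\,dx_j$ is
\[
\sum_jH_j|p_j|^2-\Big|\sum_{i\geq1}H_ip_i-H_0p_0\Big|^2\Big/\sum_jH_j .
\]
Polarizing and substituting gives \eqref{eq:curv}. Finally, $\alpha_0=\sum_{i\geq1}\sqrt{m_i/m_0}\,\alpha_i$, so $Q$ is positive definite exactly when $m_1+\dots+m_n<m_0$.
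\end{proof}

Consider unit vectors. If $|\alpha|^2$ denotes $\sum_{i\geq1}|\alpha_i|^2$, then the metric is comparable to $|\alpha|^2$ on compact subsets of $\C^n$, because $m_i/H_i=1/H_i'$ is smooth and positive up to $x_i=0$. Thus the positivity of \eqref{eq:curv} in the examples below extends to the coordinate hyperplanes.

\begin{proof}[Proof of Theorem \ref{thm:examples}]
Define $\tau\in(0,1)$ by $\kappa=2n/(2-\tau)$. In both constructions we will have $H_0(x)\asymp x^\tau$ for large $x$, and $H_i\geq H_0$. The distance from the origin is then comparable to $x_0^{1-\tau/2}$, which is much larger than $\sqrt{x_0}$. So the torus orbits disappear in every blow-down. Since the volume form is $dx\,d\theta$, we also have $V(r)\asymp r^\kappa$.

(1) Take a convex admissible $m$ with $m'=1/\tau$ for large arguments. Let $m_j=m$ for $0\leq j<k$, and $m_j(x)=x$ for $k\leq j\leq n$. The function $m$ is superadditive and $m(x)\geq x$, so $m_1+\dots+m_n<m_0$. By Lemma \ref{lem:curv}, $K_\C>0$. For $j\geq k$, the coordinates $\rho_j=\sqrt{2x_j}$ are negligible at large scales. The blow-downs therefore converge to the $k$-dimensional convex cone
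\[
\big\{\rho\in[0,\infty)^k:\ \rho_1^q+\dots+\rho_{k-1}^q\leq\rho_0^q\big\},\qquad q=\frac2{2-\tau}.
\]

(2) Let $n=2$, and put
\[
m_\infty(x)=\frac x{\tau\big(1+\delta\sin(\pi\log_2x)\big)} .
\]
Given a small $\eps>0$, choose $\delta>0$ so that $|m_\infty'-1/\tau|\leq\eps$. Let $m_0=m_1=m_2=m$, where $m$ is admissible, $m'=m_\infty'$ on $[1,\infty)$, and $m'\leq1/\tau+\eps$ everywhere. Then
\[
m(x_0)-m(x_2)\geq1+(1/\tau-\eps)x_1,\qquad m(x_1)\leq(1/\tau+\eps)x_1 ,
\]
and likewise with $x_1$ and $x_2$ exchanged. Hence
\[
m(x_1)+m(x_2)-m(x_0)\leq2\eps\min(x_1,x_2)-1 .
\]
By Lemma \ref{lem:curv}, we only need to check the curvature where the left hand side is nonnegative. There $x_1,x_2\geq1$, and the numbers $\mu_i=m(x_i)/m(x_0)\leq1$ satisfy $\mu_1+\mu_2-1\leq2\eps\min(\mu_1,\mu_2)$.

If $Q(\alpha,\alpha)$ and $Q(\beta,\beta)$ are both positive, so is \eqref{eq:curv}. Suppose then that $Q(\alpha,\alpha)\leq0$, with $|\alpha_1|^2+|\alpha_2|^2=1$. By Lagrange's identity,
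\[
0\geq Q(\alpha,\alpha)\geq-2\eps\min(\mu_1,\mu_2)+\big(\sqrt{\mu_2}\,|\alpha_1|-\sqrt{\mu_1}\,|\alpha_2|\big)^2 .
\]
For small $\eps$ this forces $|\alpha_i|^2\geq\mu_i/4$ for $i=1,2$. Indeed, if $|\alpha_1|^2<\frac12$, then $|\alpha_1|\geq\sqrt{\mu_1}(2^{-1/2}-\sqrt{2\eps})$, and similarly for $\alpha_2$. Since $Q(\beta,\beta)\leq|\beta_1|^2+|\beta_2|^2$, we get
\[
Q(\alpha,\alpha)Q(\beta,\beta)\geq-8\eps\big(|\alpha_1\beta_1|^2+|\alpha_2\beta_2|^2\big).
\]
As $m'(x_i)-1\geq1/\tau-1-\eps$, the expression \eqref{eq:curv} is positive provided that $9\eps<1/\tau-1$. Thus $K_\C>0$.

Let $H_\infty>0$ solve $H_\infty'/H_\infty=1/m_\infty$, so that $H_\infty(4x)=4^\tau H_\infty(x)$. The ratio $H/H_\infty$ has a positive limit at infinity. The orbit space is the graph of $\rho_0$ over the $(\rho_1,\rho_2)$-quadrant, with both partial derivatives between $0$ and $1$. Its rescalings subconverge in $C^1$ away from the origin. So every asymptotic cone is, up to scale, the completion of the quadrant with the metric
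\[
\frac{dx_1^2}{H_\infty(x_1)}+\frac{dx_2^2}{H_\infty(x_2)}+\frac{(dx_1+dx_2)^2}{H_\infty(x_1+x_2)} .
\]
This is the surface $x(\rho_1)+x(\rho_2)=x(\rho_0)$ in $\R^3$, where $x(\rho)$ is the inverse of $\int_0^xH_\infty^{-1/2}$. Since $x''=H_\infty'/2$, its second fundamental form is a nonzero multiple of the form $Q$ defined by $m_\infty$. Its Gauss curvature therefore has the sign of
\[
m_\infty(x_1+x_2)-m_\infty(x_1)-m_\infty(x_2).
\]
On the diagonal $x_1=x_2$ this is the sign of $\sin(\pi\log_2x_1)$, which takes both values. A metric cone is flat wherever it is a smooth surface, so this space is not a metric cone. Since $x\mapsto4x$ is a homothety, the curvature is unbounded below near the origin, so it is not an Alexandrov space either.
\end{proof}

\section{Further discussion}\label{sec:further}

The proof of Theorem \ref{thm:main} uses \eqref{eq:hyp} only along the sequence $r_i$, since $V(r)/r^{2n}$ is nonincreasing. If $M$ has positive sectional curvature, it is Stein and contractible, and its asymptotic cone is unique. We conclude that in this case either the cone has dimension at most $n$, or $V(r)\geq c\,r^{2n}(\log r)^{-n(n-1)}$ for all large $r$.

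We have not been able to remove the logarithm, which comes from the three circle estimate in Lemma \ref{lem:pole}. It would be interesting to know whether $V(r)=o(r^{2n})$ already implies the conclusion of Theorem \ref{thm:main}. We also remark that the dimension in Definition \ref{def:dim} agrees with the Hausdorff dimension for Alexandrov spaces, but can be smaller for general Ricci limit spaces. We do not know whether the two can differ in the present setting.

\end{document}
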